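\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ang}{\nabla_{\!\mathrm{ang}}}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1: #2}}

\begin{document}
\title[Polynomial bounds for slightly supercritical wave equations]{Polynomial bounds and global regularity for slightly supercritical wave equations}
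\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and scattering for $\Box u=|u|^{4+\delta}u$ in three space dimensions whenever $\delta\le c(1+\cE)^{-2}$, where $\cE$ is a scale-invariant version of the energy. The range known so far was exponentially small in a power of the energy. The critical spacetime norm is bounded by a polynomial in $\cE$, which for $\delta=0$ confirms a conjecture of Tao. We also remove the symmetry assumption from Tao's global regularity theorem for $\Box u=u^5\log(2+u^2)$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns real-valued solutions of the defocusing problem
\begin{equation}\label{eq:nlw}
\begin{cases}\Box u=|u|^{p-1}u,\\ (u,u_t)(0)=(u_0,u_1)\in\cH:=(\dot H^1\cap\dot H^2)\times H^1,\end{cases}
\end{equation}
on $\R\times\R^3$, with $\Box=-\partial_{tt}+\Delta$ and $p=5+\delta$. The flow conserves the energy
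\[
E=\int\frac12u_t^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\,dx .
\]
The symmetry $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ multiplies $E$ by $\lambda^{-\delta/(p-1)}$, so the problem is energy-supercritical when $\delta>0$. Let $u_l$ be the free wave with data $(u_0,u_1)$, which is bounded by Sobolev embedding. We measure the data by the scale-invariant quantity
\[
\cE:=E\,\norm{u_l}_{L^\infty(\R\times\R^3)}^{\delta/2}.
\]

\begin{theorem}\label{thm:main}
There are universal constants $c,C,N>0$ such that, if $\delta\in[0,1)$ and
\begin{equation}\label{eq:hyp}
\delta\,(1+\cE)^2\le c,
\end{equation}
then \eqref{eq:nlw} has a unique global solution $(u,u_t)\in C(\R,\cH)$. It scatters in $\cH$ as $t\to\pm\infty$ and satisfies
\begin{align}
\norm u_{L^\infty(\R\times\R^3)}&\le e^{C(1+\cE)^2}\norm{u_l}_{L^\infty(\R\times\R^3)},\label{eq:m1}\\
\sup_t\norm{(u,u_t)(t)}_{\dot H^2\times\dot H^1}&\le e^{C(1+\cE)^2}\norm{(u_0,u_1)}_{\dot H^2\times\dot H^1},\label{eq:m2}\\
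\norm u_{L^{2(p-1)}(\R\times\R^3)}&\le C(1+\cE)^N.\label{eq:m3}
\end{align}
For data with $\norm{(u_0,u_1)}_\cH\le M_0$, condition \eqref{eq:hyp} holds if
\[
\delta\le c'\min\Big\{\frac1{(1+E)^2},\frac1{\log(2+M_0)}\Big\},\qquad\text{and also if}\qquad\delta\le\frac{c'}{(1+M_0)^{12}},
\]
where $c'>0$ is universal.
\end{theorem}

\begin{corollary}\label{cor:crit}
For all data in $\dot H^1\times L^2$, the solution $u\in C_t\dot H^1_x\cap L^4_tL^{12}_x$ of $\Box u=u^5$ satisfies
\[
\norm u_{L^4_tL^{12}_x(\R\times\R^3)}+\norm u_{L^8(\R\times\R^3)}\le C(1+E)^N
\]
with universal $C$ and $N$.
\end{corollary}

\begin{theorem}\label{thm:log}
The equation $\Box u=u^5\log(2+u^2)$ has a global smooth solution for all data $u_0,u_1\in C^\infty(\R^3)$. If the data have compact support, the solution lies in $L^8\cap L^\infty(\R\times\R^3)$ and scatters in $\cH$.
\end{theorem}

For $p=5$, global regularity is due to Struwe \cite{Struwe} in the radial case and to Grillakis \cite{Grillakis} in general; see also \cite{SS}. Bahouri and G\'erard \cite{BG} showed that the Strichartz norms are bounded by a function of the energy. This function is polynomial for radial data \cite{GSV}. For general data Tao \cite{Tao1} obtained $C(1+E)^{CE^{105/2}}$ and tentatively conjectured a polynomial bound. Corollary \ref{cor:crit} proves this conjecture. A bound of a different type, involving further norms of the solution, is in \cite{Dodson}.

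The closest result to Theorem \ref{thm:main} is that of Colombo and Haffter \cite{CH}, who first proved global regularity for $\delta<\delta_0(M_0)$. For large $E$, their bound for the norm in \eqref{eq:m3} has the form $(CE)^{CE^{352}}$. Their bound for the growth of the $\cH$ norm is the exponential of this, and the $\delta_0$ produced by their proof is at most of the order of its reciprocal. Theorem \ref{thm:main} removes one exponential from each of the three quantities. Theorem \ref{thm:log} was proved for radial data by Tao \cite{Tao2}, and Shih \cite{Shih} raised the power of the logarithm to $4/3$, again for radial data. Without symmetry, the best previous result we know is Roy's \cite{Roy}, for $u^5(\log\log(10+u^2))^a$ with $a<8/225$.

The main ingredient is a set of estimates that are uniform over a class of equations
\begin{equation}\label{eq:f}
\Box u=f(u).
\end{equation}
We call $f\in C^\infty(\R)$ \emph{admissible} if it is odd and $0\le3f(v)\le vf'(v)\le7f(v)$ for $v>0$. We call it \emph{tame} if, in addition, $|f(v)|\le|v|^5$ and $f(v)/v^3$ is bounded. A \emph{classical solution} is a smooth solution on $\R\times\R^3$ with compactly supported data. Its energy is defined with the potential $F(v)=\int_0^vf$.

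\begin{theorem}[A priori bounds]\label{thm:apriori}
There are universal $C,N$ such that, for every tame $f$, every classical solution of \eqref{eq:f} with energy $E$ satisfies on $\R\times\R^3$
\begin{align}
\norm u_{L^\infty}&\le e^{C(1+E)^2}\norm{u_l}_{L^\infty},\label{eq:a1}\\
\norm u_{L^8}+\norm{f(u)}_{L^1L^2}&\le C(1+E)^N,\label{eq:a2}\\
\norm{\nabla\nabla_{t,x}u}_{L^\infty L^2}+\norm{\nabla f(u)}_{L^1L^2}&\le e^{C(1+E)^2}\norm{\nabla\nabla_{t,x}u(0)}_{L^2}.\label{eq:a3}
\end{align}
\end{theorem}

\begin{remark}
We do not obtain a $\delta_0$ independent of the data, and to our knowledge it is open whether one exists. Blow-up occurs for certain defocusing systems in three dimensions for every $p>5$ \cite{Tao3}, and for the scalar equation in higher dimensions \cite{CIP,SWZ}. We do not claim that the exponent $2$ in \eqref{eq:hyp} is optimal, and we do not compute $N$. Polynomial growth in Corollary \ref{cor:crit} cannot be avoided: data made of many distant copies of one bump give $\norm u_{L^8}^8\gtrsim E$.
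\end{remark}

The proofs in \cite{Roy,CH} bound a spacetime norm first and then propagate regularity, at the cost of an exponential. We prove the amplitude bound \eqref{eq:a1} directly. As in \cite{Jorgens,Struwe,Grillakis}, we combine Kirchhoff's formula with flux estimates. The dilation identity bounds a weighted flux of potential energy through every cone contained in a given one; weighted fluxes of this kind were used by Yang \cite{Yang} to prove pointwise decay. We show that the amplitude cannot keep growing past a scale at which the flux through the given cone is much smaller than $1/E$. The total flux is $O(E)$, so such a scale occurs among any $CE^2$ consecutive dyadic scales.

The proof of \eqref{eq:a2} is an induction on energy, a method introduced by Bourgain \cite{Bourgain} and applied to this problem in \cite{Tao1}. What is new is that each step lowers the energy by a fixed \emph{factor}. We cover spacetime by regions on which $u$ agrees with solutions of smaller invariant mass, and a Lorentz boost, as in \cite{KM}, turns mass into energy. Only $O(\log E)$ steps are needed, and each loses a constant.

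\section{Preliminaries}

\subsection{Nonlinearities}\label{sec:nonlin}
If $f$ is admissible, $F$ is even and nondecreasing in $|v|$, and integrating $3f\le vf'\le7f$ gives
\begin{equation}\label{eq:F}
0\le4F(v)\le vf(v)\le8F(v).
\end{equation}
Hence, at any $v$ with $|f(v)|\le|v|^5$,
\begin{equation}\label{eq:F2}
|f(v)|^{6/5}\le8F(v),\qquad F(v)\le v^6,\qquad|f'(v)|\le7v^4 .
\end{equation}
A smooth solution continues as long as it stays bounded \cite{Sogge}. For tame $f$ the growth is at most cubic, so all data in $C_c^\infty$ give classical solutions \cite{Jorgens}.

We use two changes of unknown, both of which preserve admissibility. The rescaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ replaces $f$ by $\lambda^{5/2}f(\lambda^{-1/2}\cdot)$, and preserves the energy and the bound $|f(u)|\le|u|^5$. The map $u\mapsto G^{1/4}u$ replaces $f$ by $G^{1/4}f(G^{-1/4}\cdot)$, multiplies the energy by $G^{1/2}$, and turns $|f(u)|\le G|u|^5$ into $|f(u)|\le|u|^5$.

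Suppose that $f(v)=g(v)v^5$, with $g$ smooth, even, positive and $0\le vg'\le2g$. Then $f$ is admissible. Given $M>0$, take a smooth odd $\varphi$, concave and nondecreasing on $[0,\infty)$, with $\varphi(v)=v$ on $[0,M]$ and $\varphi\le2M$. Set
\begin{equation}\label{eq:trunc}
f^M(v):=g(\varphi(v))\,\varphi(v)^2v^3 .
\end{equation}
Since $0\le v\varphi'/\varphi\le1$, the function $f^M$ is admissible. It equals $f$ on $[-M,M]$, satisfies $|f^M|\le|f|$, and becomes tame after the second change of unknown with any $G\ge g(2M)$.

\subsection{Energy flux and Lorentz boosts}
For $X=(X^0,\vec X)$ and $Y=(Y^0,\vec Y)$, the energy-momentum tensor is
\[
\bT(X,Y)=Xu\,Yu+(X^0Y^0-\vec X\cdot\vec Y)\big(\tfrac12|\nabla u|^2-\tfrac12u_t^2+F(u)\big).
\]
It is divergence free on solutions. It also obeys the algebraic dominant energy inequality
\begin{equation}\label{eq:dec}
\bT(X,Y)\ge(X^0Y^0-\vec X\cdot\vec Y)F(u)\ge0\qquad\text{if }|\vec X|\le X^0,\ |\vec Y|\le Y^0 .
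\end{equation}
Let $e=\bT(\partial_t,\partial_t)$ be the energy density. For $|\beta|\le1$ put
\begin{equation}\label{eq:ebeta}
e_\beta:=e+u_t\,\beta\cdot\nabla u=\tfrac12|\nabla u+\beta u_t|^2+\tfrac12(1-|\beta|^2)u_t^2+F(u).
\end{equation}
With $\omega=(x-y)/|x-y|$, the energy-flux identity reads
\begin{equation}\label{eq:flux}
\frac d{dt}\int_{|x-y|<t-\tau}e\,dx=\int_{|x-y|=t-\tau}e_\omega\,dS .
\end{equation}

A Lorentz boost with velocity $|\beta|<1$ maps a classical solution to a classical solution with the same $L^8(\R\times\R^3)$ norm. By the divergence theorem, the new energy is $\gamma\int e_\beta\,dx=\gamma(E-\beta\cdot P)$, where $\gamma=(1-|\beta|^2)^{-1/2}$ and $P=-\int u_t\nabla u\,dx$. If $u\ne0$, then \eqref{eq:ebeta} and compact support give $|P|<E$. The boost with $\beta=P/E$ then has energy equal to the \emph{mass} $m(u):=(E^2-|P|^2)^{1/2}$. Note that $m(u)\le E$ and
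\begin{equation}\label{eq:mass}
m(u)^2\le2E\int e_\beta\,dx\qquad\text{for every constant }\beta\text{ with }|\beta|\le1 .
\end{equation}

\subsection{Strichartz estimates}
For $2<q\le\infty$, $\frac1q+\frac3r=\frac12$ and $t_0\in I$, we have \cite{Sogge}
\begin{equation}\label{eq:str}
\norm u_{L^q(I,L^r)}+\norm{\nabla_{t,x}u}_{L^\infty(I,L^2)}\lesssim_q\norm{\nabla_{t,x}u(t_0)}_{L^2}+\norm{\Box u}_{L^1(I,L^2)} .
\end{equation}
We only need $(q,r)=(3,18),(4,12),(5,10),(8,8)$.

\subsection{Constants}
Constants denoted by $C$ or implied by $\lesssim$ are universal. In particular they do not depend on $f$ or $\delta$.

\section{Weighted flux estimates in forward wave cones}\label{sec:cones}
It is convenient to place the data at a time $T>0$ and to solve towards the vertex of
\[
K:=\{(t,x):|x|\le t,\ 0<t\le T\}.
\]
In this section and the next, $f$ is admissible and $u$ is a smooth solution of \eqref{eq:f} on $K$, possibly singular at the vertex. The letter $E$ denotes any number such that
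\begin{equation}\label{eq:E}
\int_{|x|<t}\Big(e+\frac{u^2}{t^2}\Big)dx\le E\qquad\text{for all }0<t\le T .
\end{equation}
For a solution defined on all of space, nine times the energy will do, by Hardy's inequality. If $u_l$ is the free wave with the data of $u$ at time $T$, then for $z=(\tau,y)\in K$ Kirchhoff's formula gives
\begin{equation}\label{eq:kir}
u(z)=u_l(z)-\frac1{4\pi}\int_{S^2}\int_0^{T-\tau}f\big(u(\tau+s,y+s\omega)\big)\,s\,ds\,d\omega .
\end{equation}
We record the flux through the boundary of $K$ by
\[
\psi(s,\omega):=s\,u(s,s\omega),\qquad h(s):=\int_{S^2}\psi_s^2\,d\omega,\qquad D(R):=\int_0^Rs\,h(s)\,ds,
\]
with $h(s):=0$ for $s>T$.

\begin{lemma}[Weighted flux]\label{lem:flux}
We have $\int_0^\infty h\,ds\lesssim E$ and
\begin{equation}\label{eq:slice}
\int_{|x|<R}e_{x/R}(R,x)\,dx\le\frac{2D(R)}R\qquad\text{for }0<R\le T .
\end{equation}
Moreover, for $z=(\tau,y)\in K$ and $R\ge\tau$, the function
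\[
\Phi(\omega):=\int_0^{\min\{R,T\}-\tau}F\big(u(\tau+s,y+s\omega)\big)s^2\,ds
\]
satisfies
\begin{equation}\label{eq:Phi}
\int_{S^2}\Phi\,d\omega\le E,\qquad\int_{S^2}(\tau-y\cdot\omega)\,\Phi\,d\omega\le D(R).
\end{equation}
\end{lemma}

\begin{proof}
On the boundary of $K$ we have $\psi_s^2=s^2(u_t+\omega\cdot\nabla u)^2+\partial_s(su^2)\le2s^2e_\omega+\partial_s(su^2)$. Hence \eqref{eq:flux} gives
\[
\int_0^Th\,ds\le2E+\frac1T\int_{|x|=T}u^2\,dS=2E+\frac1{T^2}\int_{|x|<T}\dv(xu^2)\,dx\lesssim E .
\]
The first bound in \eqref{eq:Phi} also follows from \eqref{eq:flux}. For the remaining bounds we may assume $R\le T$.

Let $S=t\partial_t+x\cdot\nabla$. Multiplication of the equation by $Su+u$ gives the dilation identity
\begin{equation}\label{eq:dil}
\partial_t\big(\bT(S,\partial_t)+uu_t\big)-\sum_j\partial_j\big(\bT(S,\partial_j)+u\,\partial_ju\big)=4F(u)-uf(u).
\end{equation}
Define $\tilde\bT$ by the same formula as $\bT$, with $u_t$ replaced by $u_t+u/t$ and $F$ by $F+u^2/t^2$. Put $\cQ=\tilde\bT(S,\partial_t)$ and $\cP_j=-\tilde\bT(S,\partial_j)$. Expanding, we find
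\[
\cQ=\bT(S,\partial_t)+uu_t+\dv\frac{xu^2}{2t},\qquad\cP_j=-\bT(S,\partial_j)-u\,\partial_ju-\partial_t\frac{x_ju^2}{2t}.
\]
Thus $\partial_t\cQ+\dv\cP=4F-uf$. Since \eqref{eq:dec} is algebraic, it holds for $\tilde\bT$. Therefore, on $K$,
\begin{equation}\label{eq:pos}
\cQ\ge0,\qquad\cQ-\omega\cdot\cP=\tilde\bT\big(S,(1,\omega)\big)\ge(t-x\cdot\omega)F(u)\quad\text{for }\omega\in S^2 .
\end{equation}
When $x=t\omega$, we have exactly $\cQ-\omega\cdot\cP=t(u_t+\omega\cdot\nabla u+u/t)^2=\psi_s^2/t$. By \eqref{eq:E}, $\int_{|x|<t}\cQ\,dx\lesssim tE$, which tends to $0$ with $t$. Integration over $K\cap\{t\le R\}$ thus yields
\begin{equation}\label{eq:D}
\int_{|x|<R}\cQ(R,x)\,dx+\iint_{K\cap\{t\le R\}}(uf-4F)\,dx\,dt=D(R),
\end{equation}
and both integrands are nonnegative. Formula \eqref{eq:ebeta} gives $e_{x/t}\le2\cQ/t$, which proves \eqref{eq:slice}.

Now integrate over the smaller cone $\{|x-y|\le t-\tau,\ t\le R\}\subset K$. Its lateral flux equals the left side of \eqref{eq:D} with both domains restricted to that cone, so it is at most $D(R)$. On the lateral boundary $t-x\cdot\omega=\tau-y\cdot\omega$, and \eqref{eq:pos} completes the proof.
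\end{proof}

The two bounds in \eqref{eq:Phi} control the contribution of a set of times $J$ to \eqref{eq:kir}. Write
\[
I(z,J):=\int_{S^2}\int_{\tau+s\in J\cap[\tau,T]}\big|f\big(u(\tau+s,y+s\omega)\big)\big|\,s\,ds\,d\omega,\qquad k(z,R):=\frac{E\,D(R)}\tau .
\]

\begin{lemma}\label{lem:I}
Let $z=(\tau,y)\in K$, $J\subset[\tau,R]$ and $k=k(z,R)$. Assume $|f(u)|\le|u|^5$ on $K\cap\{t\ge\tau\}$.
\begin{enumerate}[(i)]
\item If $J\subset[\tau+s_0,R]$, then $I(z,J)\lesssim s_0^{-1/2}\min\{E^{5/6},E^{1/2}k^{1/6}\}$.
\item If $|u|\le M$ on $K\cap\{t\in J\}$, then $I(z,J)\lesssim M\min\{k^{1/3},M(R/E)^{1/2}k^{1/2}\}$.
\end{enumerate}
\end{lemma}

The first bound in (i) is the long-range estimate of \cite{Tao1}.

\begin{proof}
Let $\Phi_J\le\Phi$ be the part of $\Phi$ coming from $\tau+s\in J$, and put $d=D(R)/\tau=k/E$. Since $|y|\le\tau$, the set $\{\omega:\tau-y\cdot\omega\le\ell\}$ has area at most $4\pi\ell/\tau$. By \eqref{eq:Phi}, the area of $\{\Phi_J>\lambda\}$ is at most $4\pi\ell/\tau+D(R)/(\ell\lambda)$ for every $\ell>0$, and also at most $E/\lambda$. Hence
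\begin{equation}\label{eq:dist}
|\{\Phi_J>\lambda\}|\lesssim\min\{(d/\lambda)^{1/2},E/\lambda\}.
\end{equation}
Splitting the layer-cake integral at $\lambda=E^2/d$, we get
\[
\int_{S^2}\Phi_J^{2/3}\,d\omega\lesssim(Ed)^{1/3}=k^{1/3},\qquad\int_{S^2}\Phi_J^{5/6}\,d\omega\lesssim E^{2/3}d^{1/6}=E^{1/2}k^{1/6}.
\]
H\"older's inequality also gives $\int\Phi_J^{5/6}\,d\omega\lesssim E^{5/6}$. On a single ray, \eqref{eq:F2} and H\"older's inequality give
\[
\int_{s\ge s_0,\ \tau+s\in J}|f(u)|\,s\,ds\lesssim\Phi_J^{5/6}\Big(\int_{s_0}^\infty s^{-4}\,ds\Big)^{1/6}\lesssim\Phi_J^{5/6}s_0^{-1/2},
\]
and (i) follows.

In case (ii), the part $s\le s_0$ of the ray contributes at most $M^5s_0^2$. With $s_0=\Phi_J^{1/3}M^{-2}$, the whole ray contributes $O(M\Phi_J^{2/3})$. This gives the first bound. For the second, note that $\Phi_J\le M^6R^3$. The first term in \eqref{eq:dist} then gives $\int\Phi_J^{2/3}\,d\omega\lesssim d^{1/2}(M^6R^3)^{1/6}$.
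\end{proof}

\section{The amplitude below a scale of small flux}
We measure the flux near the scale $\rho$ by
\[
\kappa(\rho):=\int_0^\infty\min\{s/\rho,\rho/s\}^{1/20}h(s)\,ds .
\]
Fubini's theorem, Lemma \ref{lem:flux} and the definition of $D$ give
\begin{equation}\label{eq:kappa}
\int_0^\infty\kappa(\rho)\frac{d\rho}\rho\lesssim E,\qquad\frac{D(R)}R\le\kappa(R)\le\max\{R/\rho,\rho/R\}^{1/20}\kappa(\rho).
\end{equation}

\begin{prop}\label{prop:good}
There is a universal $\eps_0>0$ with the following property. Let $E\ge1$, $\rho>0$ and $t_0\ge0$. Assume that
\[
|f(u)|\le|u|^5\ \text{on }K\cap\{t\ge t_0\},\qquad|u_l|\le\rho^{-1/2}\ \text{on }K\cap\{t\le2\rho\},\qquad E\kappa(\rho)\le\eps_0 .
\]
Then $|u|\lesssim E^7\rho^{-1/2}$ on $K\cap\{t_0\le t\le\rho\}$.
\end{prop}

\begin{proof}
Rescale so that $\rho=1$. All points $z=(\tau,y)$ below lie in $K\cap\{t\ge t_0\}$. By \eqref{eq:kappa},
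\begin{equation}\label{eq:k}
k(z,R)\le\eps_0\frac R\tau\max\{R,R^{-1}\}^{1/20}.
\end{equation}
For $\tau\le2$ and $0<s_0\le1$, apply Lemma \ref{lem:I}(i) to $[\tau+s_0,4]$ and to the intervals $[2^j,2^{j+1}]$, $j\ge2$. The series $\sum_j2^{-j/2}2^{7j/40}$ converges, so
\begin{equation}\label{eq:far}
I(z,[\tau+s_0,\infty))\lesssim s_0^{-1/2}\min\{E^{5/6},E^{1/2}\tau^{-1/6}\}.
\end{equation}

\step{1}{We show that $|u(z)|\le C_0E^{1/2}$ for $\frac12\le\tau\le1$, with $C_0\ge1$ universal.}

Let $X$ be the supremum of $(2-\tau)^{1/2}|u(z)|$ over $\frac12\le\tau<2$; it is finite by smoothness. For such $z$ take $s_0=1-\tau/2$. At times in $[\tau,\tau+s_0]$ we have $|u|\le Xs_0^{-1/2}$, and $k(z,2)\lesssim\eps_0$. By \eqref{eq:kir}, Lemma \ref{lem:I}(ii) and \eqref{eq:far},
\[
|u(z)|\le1+Cs_0^{-1/2}\big(\eps_0^{1/3}X+E^{1/2}\big).
\]
Thus $X\lesssim\eps_0^{1/3}X+E^{1/2}$, which gives the claim for $\eps_0$ small.

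\step{2}{Let $b=\frac9{20}$, $B=C_1E^{1/2}$, $t_1=B^{-25}$ and $w(t)=B\max\{t,t_1\}^{-b}$. If $C_1$ is large, and $\eps_0$ is small in terms of $C_1$, then $|u(z)|\le w(\tau)$ for $\tau\le1$.}

We have $|u(z)|\le w(\tau)/2$ for $\frac12\le\tau\le1$ by Step 1. The same holds for $\tau=T$ if $T\le1$, since $u=u_l$ there. By continuity, it suffices to fix $\tau\le\frac12$, assume $|u|\le w(t)$ on $K\cap\{\tau\le t\le1\}$, and prove $|u(z)|\le w(\tau)/2$.

Suppose first that $\tau\ge t_1$. For $R=2^{-j}\in[\tau,1]$ let $J_R=[R/2,R]\cap[\tau,1]$. At these times $|u|\le M:=2BR^{-b}$. The geometric mean of the two bounds in Lemma \ref{lem:I}(ii), together with \eqref{eq:k}, gives
\begin{align*}
I(z,J_R)&\lesssim M^{3/2}(R/E)^{1/4}k(z,R)^{5/12}
\lesssim BR^{-b}\,C_1^{1/2}R^{1/40}\,\eps_0^{5/12}(R/\tau)^{5/12}R^{-1/48}\\
&\le C_1^{1/2}\eps_0^{5/12}(\tau/R)^{1/30}w(\tau).
\end{align*}
Summing over $R$ and using \eqref{eq:far} with $s_0=\frac12$, we obtain
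\[
|u(z)|\le1+CE^{1/2}\tau^{-1/6}+CC_1^{1/2}\eps_0^{5/12}w(\tau)\le\tfrac12w(\tau).
\]

Suppose now that $\tau<t_1$, so that $w(\tau)=B^{49/4}$. Since $w$ is nonincreasing,
\[
I(z,[\tau,1])\lesssim\int_0^1w(s)^5s\,ds\lesssim B^5t_1^{2-5b}=B^4t_1^{1/5}w(\tau)=B^{-1}w(\tau).
\]
By \eqref{eq:far}, $|u(z)|\le1+CE^{5/6}+CB^{-1}w(\tau)\le\frac12w(\tau)$. This proves Step 2. The proposition follows, because $w\le B^{49/4}\lesssim E^7$.
\end{proof}

\begin{corollary}\label{cor:amp}
Suppose that $u$ is smooth up to the vertex, that $|f(u)|\le|u|^5$ on $K$, and that $|u_l|\le\rho_0^{-1/2}$ on $K\cap\{t\le2\rho_0\}$. Then $|u(0,0)|\le e^{C(1+E)^2}\rho_0^{-1/2}$.
\end{corollary}

\begin{proof}
By the first bound in \eqref{eq:kappa}, there is $\rho\in[e^{-C(1+E)^2}\rho_0,\rho_0]$ with $(1+E)\kappa(\rho)\le\eps_0$. Apply Proposition \ref{prop:good} with $t_0=0$ and with $1+E$ in place of $E$.
\end{proof}

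\section{Covering by solutions of smaller mass}
In this section $f$ is tame, $u$ is a classical solution, and $E>0$ is again its energy. By a \emph{cover} of a set we mean a countable family of open sets $U_i$ whose union contains it, together with classical solutions $u_i$ of the same equation such that $u=u_i$ on $U_i$.

\begin{prop}\label{prop:cover}
There is a universal $\theta\in(0,1)$ such that every slab $[-T,T]\times\R^3$ has a cover with
\[
\sup_im(u_i)\le\theta E,\qquad\sum_im(u_i)^4\lesssim E^4 .
\]
\end{prop}

The masses will be estimated through the conformal identity \cite{Strauss}. Write $z=(t,x)$, $r=|x|$, $|z|^2=t^2+r^2$ and $\beta(z)=2tx/|z|^2$. Let $\ang$ be the angular part of the gradient.

\begin{lemma}\label{lem:conf}
If $v$ is a classical solution of \eqref{eq:f} with any admissible nonlinearity, then for all $t$
\[
\int|z|^2\Big(e_{\beta(z)}+\frac{v^2}{r^2}\Big)dx\lesssim\int r^2e(0,x)\,dx ,
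\]
where the densities are those of $v$.
\end{lemma}

\begin{proof}
Let $\cK(t)=\int\big(|z|^2e_{\beta(z)}+2tvv_t-v^2\big)dx$. Local conservation of energy and \eqref{eq:dil} give $\cK'=-2t\int(vf-4F)\,dx$. By \eqref{eq:F}, $\cK(t)\le\cK(0)\le\int r^2e(0,x)\,dx$. With $L=r\partial_t+t\partial_r$ and $Z=|z|^2(|\ang v|^2+2F)$, we have
\begin{equation}\label{eq:SL}
2|z|^2e_{\beta(z)}=(Sv)^2+(Lv)^2+Z .
\end{equation}
Use $2\int rvv_r\,dx=-3\int v^2\,dx$ and $2\int vv_r/r\,dx=-\int v^2/r^2\,dx$ to write $\cK$ in two ways:
\[
2\cK=\int(Sv+2v)^2+(Lv)^2+Z\,dx=\int(Sv+v)^2+\Big(Lv+\frac{tv}r\Big)^2+Z\,dx .
\]
Taking differences, we see that $v$, $tv/r$, $Sv$ and $Lv$ all have squared $L^2$ norm $O(\cK)$.
\end{proof}

For $R>0$ set
\[
\eta(R):=\frac1{ER^2}\int_{r<8R}(r^2e+u^2)(0,x)\,dx .
\]
Hardy's inequality shows that, for every $R_0>0$,
\begin{equation}\label{eq:sum}
\sum_{j\in\mathbb Z}\eta(2^jR_0)\lesssim\frac1E\int\Big(e+\frac{u^2}{r^2}\Big)(0,x)\,dx\lesssim1 .
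\end{equation}

\begin{lemma}[Covering of a shell]\label{lem:shell}
If $\eta=\eta(R)$ is positive and smaller than a universal constant, then $\{R/2\le|z|\le R\}$ has a cover with $m(u_i)\lesssim\eta^{1/3}E$ and $\sum_im(u_i)^4\lesssim\eta E^4$.
\end{lemma}

\begin{proof}
Multiply the data of $u$ at time $0$ by a cutoff equal to $1$ on $B(0,4R)$ and supported in $B(0,8R)$. All cutoffs take values in $[0,1]$, so they do not increase $F(u)$. The resulting solution equals $u$ on $\{|z|\le2R\}$. Lemma \ref{lem:conf} and \eqref{eq:SL} give, for every $t$,
\begin{equation}\label{eq:shell}
\int_{\{x:\,R/4\le|z|\le2R\}}\Big(e_{\beta(z)}+|\ang u|^2+\frac{u^2}{r^2}\Big)dx\lesssim\eta E .
\end{equation}

Put $\eps=\eta^{1/3}$ and $\rho=\eps R$. Let $z_i=(t_i,x_i)$ be the points of $\rho\mathbb Z^4$ within distance $\rho$ of the shell. Take $\zeta_i$ equal to $1$ on $B(x_i,3\rho)$ and supported in $B_i=B(x_i,4\rho)$, with $|\nabla\zeta_i|\lesssim1/\rho$. Let $u_i$ be the solution with data $\zeta_i\,(u,u_t)(t_i)$ at time $t_i$. Then $u=u_i$ on $U_i=\{|z-z_i|<2\rho\}$, and these sets cover the shell. The spatial integrals below are taken at time $t_i$.

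We first bound the cutoff error $H_i:=\rho^{-2}\int_{B_i}u^2\,dx$. Each sphere $S_r=\{|x|=r\}$ that meets $B_i$ lies in the domain of \eqref{eq:shell}, and $S_r\cap B_i$ has area $O(\rho^2)$. By H\"older's inequality and the Gagliardo--Nirenberg inequality on $S_r$,
\begin{align*}
\int_{S_r\cap B_i}u^2\lesssim\rho\norm u_{L^4(S_r)}^2
&\lesssim\rho\norm u_{L^2(S_r)}\big(\norm{\ang u}_{L^2(S_r)}+\norm{u/r}_{L^2(S_r)}\big)\\
&\lesssim\rho R\int_{S_r}\Big(|\ang u|^2+\frac{u^2}{r^2}\Big).
\end{align*}
Integration in $r$ gives $H_i\lesssim\eps^{-1}\eta E=\eps^2E$. For fixed $t$, the balls $B_i$ with $t_i=t$ have bounded overlap. Hence $\sum_{t_i=t}H_i\lesssim\eps^{-2}\eta E\le E$, and
\begin{equation}\label{eq:sumE}
\sum_{t_i=t}E(u_i)\lesssim\sum_{t_i=t}\Big(\int_{B_i}e\,dx+H_i\Big)\lesssim E .
\end{equation}

Next let $\nu(z)=(2tx,t^2-r^2)/|z|^2\in S^3$. By \eqref{eq:ebeta}, $e_{\beta(z)}=\frac12|(\nabla u,0)+u_t\nu(z)|^2+F$. On $\{t_i\}\times B_i$ we have $|\nu(z)-\nu(z_i)|\lesssim\eps$. Therefore
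\[
\int e_{\beta(z_i)}[u_i]\,dx\lesssim\int_{B_i}\big(e_{\beta(z)}+\eps^2u_t^2\big)dx+H_i\lesssim\eps^2E .
\]
Now \eqref{eq:mass} gives $m(u_i)^2\lesssim\eps^2E\,E(u_i)$, so $m(u_i)\lesssim\eps E$. There are $O(1/\eps)$ distinct times $t_i$. By \eqref{eq:sumE}, $\sum_im(u_i)^4\lesssim\eps^{-1}\eps^4E^4=\eta E^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $\eps_1\in(0,\frac14)$ be a small universal constant. Let $r_*$ be the infimum of the radii of balls that contain energy at least $(1-\eps_1)E$ at some time in $[-T,T]$. Since $e$ is bounded and compactly supported in the slab, $0<r_*<\infty$. After a spacetime translation of both $u$ and the slab, we have $\int_{r>2r_*}e(0,x)\,dx\le\eps_1E$. Put $R_0=\eps_1^{-1/2}r_*$.

\step{1}{The region $|z|\ge R_0$.}

Hardy's inequality holds both on $\R^3$ and on the exterior of a ball centred at the origin. So for $R\ge R_0$,
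\[
0<\eta(R)\lesssim\frac{r_*^2}{R^2}+\frac1E\int_{r>2r_*}\Big(e+\frac{u^2}{r^2}\Big)(0,x)\,dx\lesssim\eps_1 .
\]
Fix $\eps_1$ so small that Lemma \ref{lem:shell} applies to each $R=2^jR_0$, $j\ge0$, and gives $m(u_i)\le E/2$. By \eqref{eq:sum}, the union of these covers satisfies $\sum_im(u_i)^4\lesssim E^4$.

\step{2}{The part of the slab where $|z|\le R_0$.}

For any $\eps_2>0$ there are $a>0$ and a cutoff $\zeta$, equal to $1$ on $B(0,2a)$ and supported in $B(0,\frac12)$, with $\norm{\nabla\zeta}_{L^3}\le\eps_2$. For instance, smooth a function that is affine in $\log r$ on a long annulus. Cover the region by balls $U_i=\{|z-z_i|<ar_*\}$ with centres $z_i=(t_i,x_i)$ in the slab. Their number depends only on $\eps_1$ and $\eps_2$.

Let $\zeta_i=\zeta((\cdot-x_i)/r_*)$, and let $u_i$ have data $\zeta_i\,(u,u_t)(t_i)$ at time $t_i$. Then $u=u_i$ on $U_i$, and $\norm{u\nabla\zeta_i}_{L^2}\le\eps_2\norm u_{L^6}\lesssim\eps_2E^{1/2}$. By the definition of $r_*$,
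\[
m(u_i)\le E(u_i)\le\int_{B(x_i,r_*/2)}e(t_i,x)\,dx+C\eps_2E\le(1-\eps_1+C\eps_2)E .
\]
Choosing $\eps_2$ small proves the proposition with $\theta=1-\eps_1/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:apriori}}
We may assume $u\ne0$. Put $A=\norm{u_l}_{L^\infty}$.

\step{1}{The amplitude bound.}

Fix a point with $t\neq0$. A translation and, if necessary, a time reflection move it to the origin and the initial slice to a time $T>0$. Corollary \ref{cor:amp} with $\rho_0=A^{-2}$ gives \eqref{eq:a1}.

\step{2}{The spacetime bound.}

Let $\Sigma(E)\in[0,\infty]$ be the supremum of $\norm v_{L^8}^8/E(v)^4$ over all tame nonlinearities and all classical solutions $v$ with $0<E(v)\le E$. By \eqref{eq:str}, on any compact time interval
\[
\norm v_{L^8}+\norm v_{L^5L^{10}}\lesssim E(v)^{1/2}+\norm v_{L^5L^{10}}^5 .
\]
A continuity argument gives $\Sigma(E_0)\lesssim1$ for some universal $E_0>0$.

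Let $0<E(v)\le E$, and apply Proposition \ref{prop:cover} to $v$. Each nonzero $v_i$ has a boost with the same $L^8$ norm and with energy $m(v_i)\le\theta E$. Hence
\[
\int_{-T}^T\int v^8\,dx\,dt\le\sum_i\norm{v_i}_{L^8}^8\le\Sigma(\theta E)\sum_im(v_i)^4\le C\,\Sigma(\theta E)\,E(v)^4 .
\]
Letting $T\to\infty$, we get $\Sigma(E)\le C\,\Sigma(\theta E)$. After $O(\log(2+E))$ iterations, this shows that $\Sigma(E)$ is bounded by a polynomial in $E$.

Now split $\R$ into $O(1+E^4\norm u_{L^8}^8)$ intervals, on each of which $E\norm u_{L^8}^2$ is at most a small universal constant. On such an interval,
\[
\norm{f(u)}_{L^1L^2}\le\norm u_{L^8}^2\norm u_{L^4L^{12}}^3 .
\]
So \eqref{eq:str} and a continuity argument bound both $\norm u_{L^4L^{12}}$ and $\norm{f(u)}_{L^1L^2}$ by $CE^{1/2}$ there. Summation proves \eqref{eq:a2}.

\step{3}{The second derivatives.}

Let $Y_0=\norm{\nabla\nabla_{t,x}u(0)}_{L^2}$, and let $Y$ be the supremum of the same norm over a compact time interval containing $0$. The inequality $\norm\phi_{L^\infty}^2\lesssim\norm{\nabla\phi}_{L^2}\norm{\nabla^2\phi}_{L^2}$ gives $A\lesssim E^{1/4}Y_0^{1/2}$. Interpolation gives $\norm{\nabla u}_{L^\infty L^3}\lesssim E^{1/4}Y^{1/2}$. By \eqref{eq:F2}, \eqref{eq:str} and the first two steps,
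\[
\norm{\nabla f(u)}_{L^1L^2}\lesssim\norm u_{L^\infty}\norm u_{L^3L^{18}}^3\norm{\nabla u}_{L^\infty L^3}\le e^{C(1+E)^2}Y_0^{1/2}Y^{1/2}.
\]
Since $Y\lesssim Y_0+\norm{\nabla f(u)}_{L^1L^2}$, this proves \eqref{eq:a3}.\qed

\section{Proof of Theorem \ref{thm:log}}
Here $f(v)=g(v)v^5$ with $g(v)=\log(2+v^2)$. We have $0\le vg'\le2g$ and $F(v)\gtrsim v^6$. By finite speed of propagation, it suffices to treat compactly supported data. As in Section \ref{sec:cones}, we prescribe them at a time $T$ and solve backwards. Let $E\ge1$ be at least nine times the energy, and let $A=\norm{u_l}_{L^\infty}$. Constants denoted by $C_*$ may depend on $u$.

\step{1}{There is a universal $\mu\in(0,1)$ with the following property. Suppose that $M=|u(t_0,x_0)|$ is the maximum of $|u|$ on $\{|x-x_0|\le t-t_0,\ t\le T\}$. Suppose also that, for some $0<\ell\le\min\{1,T-t_0\}$ and some $\beta$ with $\gamma=(1-|\beta|^2)^{-1/2}\le\gamma_0$,
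\begin{equation}\label{eq:smallmass}
\gamma\int_{B(x_0,\ell)}e_\beta(t_0+\ell,x)\,dx\le\mu .
\end{equation}
Then $M\le C_*/\ell$, where $C_*$ depends only on $E$, $A$ and $\gamma_0$.}

Put $G=\log(2+M^2)$, so that $|f(u)|\le G|u|^5$ in the cone. Use boosted coordinates centred at $(t_0,x_0)$, with time $t'=\gamma(t-t_0-\beta\cdot(x-x_0))$. Let $K'$ be the part of the cone where $0<t'\le T':=\ell/(2\gamma)$. It lies in $\{t\le t_0+\ell\}$.

Apply the divergence theorem to $\bT(\gamma(1,\beta),\cdot)$ between a slice of $K'$ and the ball in \eqref{eq:smallmass}. By \eqref{eq:dec}, the boosted energy of each slice is at most $\mu$. Since $F(v)\gtrsim v^6$, H\"older's inequality shows that \eqref{eq:E} holds on $K'$ with the constant $C\mu^{1/3}$.

Let $u_l'$ be the free wave with the data of $u$ on $\{t'=T'\}$. The measure $s\,ds\,d\omega$ in \eqref{eq:kir} is Lorentz invariant. Thus, on $K'$, the difference $u_l'-u_l$ is the part of the integral term in \eqref{eq:kir} coming from $\{t'>T'\}$. At points with $t'\le T'/2$, this part involves only $s\ge T'/(4\gamma)$. Lemma \ref{lem:I}(i), applied to $G^{1/4}u$ in the original coordinates, gives at those points
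\[
|u_l'|\le A+CG^{1/6}E^{5/6}(\gamma/T')^{1/2}\le C_*G^{1/6}\ell^{-1/2}.
\]
Apply Corollary \ref{cor:amp} to $G^{1/4}u$ on $K'$. We take $\rho_0^{-1/2}=C_*G^{1/2}\ell^{-1/2}$, with $C_*$ so large that $2\rho_0\le T'/2$. The result is
\[
M\le C_*\ell^{-1/2}G^{1/4}e^{C\mu^{2/3}G}.
\]
If $C\mu^{2/3}\le\frac18$, the right side is at most $C_*\ell^{-1/2}(2+M^2)^{1/4}$. The claim follows.

\smallskip
To prove global existence, suppose that $u$ is smooth on $(0,T]\times\R^3$. By compactness of the support and translation in space, it suffices to show that $u$ is bounded near $(0,0)$. We use the cone $K$ and the functions $D$ and $\kappa$ attached to it.

\step{2}{We have $|u|\le C_*/t$ on $K$.}

Let $(t_0,x_0)$ maximise $|u|$ on $K\cap\{t\ge\tau\}$. For small $\eps>0$ take $\ell=\eps t_0$ and $\beta=(1-\eps)x_0/t_0$, so that $\gamma\le\eps^{-1/2}$. At time $t=t_0+\ell$, the ball $B(x_0,\ell)$ lies in $K$, and on it $|\beta-x/t|\le2\eps$. By \eqref{eq:slice}, the left side of \eqref{eq:smallmass} is at most
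\[
2\eps^{-1/2}D(t)/t+2\eps^{1/2}E .
\]
Since $h$ is integrable, $D(t)/t\to0$ as $t\to0$. We can therefore fix $\eps$, and then $t_*>0$, so that Step 1 applies whenever $t_0\le t_*$. It gives $|u(t_0,x_0)|\le C_*/\tau$. If $t_0>t_*$, the bound follows from smoothness.

\step{3}{The solution is bounded on $K$.}

By \eqref{eq:kappa} and the divergence of $\int_0\frac{d\rho}{\rho\log(1/\rho)}$, there is a sequence $\rho\to0$ along which $\kappa(\rho)\log(1/\rho)\to0$. For such $\rho$, let $G=\log(2+\rho^{-4})$. Let $t_0\ge0$ be the least number such that $|u|\le\rho^{-2}$ on $K\cap\{t\ge t_0\}$. For small $\rho$ in the sequence, Step 2 gives $t_0<\rho$, and moreover
\[
GE\kappa(\rho)\le\eps_0,\qquad G^{1/4}A\le\rho^{-1/2}.
\]
So Proposition \ref{prop:good} applies to $G^{1/4}u$. It gives $|u|\le C_*G^4\rho^{-1/2}<\rho^{-2}$ on $K\cap\{t_0\le t\le\rho\}$, once $\rho$ is small enough. By continuity, this forces $t_0=0$.

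\step{4}{The solution is bounded near $(0,0)$.}

Let $|u|\le B$ on $K$, and choose $t_2\in(0,T)$ with $t_2^2\max_{|v|\le B+3}|f(v)|\le1$. By \eqref{eq:kir}, the free wave with the data of $u$ at time $t_2$ is bounded by $B+1$ on $K\cap\{t\le t_2\}$. This wave is smooth everywhere, so it is bounded by $B+2$ on $\{|x|\le t+a,\ 0\le t\le t_2\}$ for some $a>0$. Kirchhoff's formula and a continuity argument give $|u|\le B+3$ on this set for $t>0$. Thus the solution is global.

\step{5}{Global bounds.}

Translate so that $T=0$. Lemma \ref{lem:conf} gives $\int e_{\beta(z)}\,dx\le C_*t^{-2}$. Let $z_0=(t_0,x_0)$ maximise $|u|$ on $[\tau,0]\times\R^3$, and suppose that $t_0\le-2$. Take $\ell=1$ and $\beta=(1-\eps)\beta(z_0)$. The left side of \eqref{eq:smallmass} is at most
\[
\eps^{-1/2}\big(C_*t_0^{-2}+CE|t_0|^{-1}+\eps E\big).
\]
For a fixed small $\eps$, Step 1 applies once $|t_0|$ is large, and bounds $|u(z_0)|$ independently of $\tau$. The same argument works for positive times, so $M:=\norm u_{L^\infty}<\infty$.

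Consequently $u$ solves the equation with the truncated nonlinearity \eqref{eq:trunc}. Theorem \ref{thm:apriori}, applied to a multiple of $u$, gives $u\in L^8$ and $f(u)\in L^1(\R,H^1)$. The latter implies scattering in $\cH$ by Duhamel's formula.\qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:crit}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the data are nonzero. Since \eqref{eq:hyp}--\eqref{eq:m3} are scale invariant, we may also assume $\norm{u_l}_{L^\infty}=1$, so that $\cE=E$. Set
\[
M:=e^{C_2(1+E)^2},\qquad c:=\frac{\log2}{C_2},
\]
with $C_2$ a universal constant to be fixed. Then \eqref{eq:hyp} says that $M^\delta\le2$.

Let $g_n(v)=(n^{-2}+v^2)^{\delta/2}$, and let $f_n$ be the truncation \eqref{eq:trunc} of $g_n(v)v^5$ at height $M$. Let $u^n$ be classical solutions of $\Box u^n=f_n(u^n)$ whose data converge to $(u_0,u_1)$ in $\cH$. For large $n$, their energies are at most $2E$ and their free evolutions are bounded by $2$.

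Since $g_n(2M)\le(3M)^\delta\le6$, the function $6^{1/4}u^n$ solves an equation with a tame nonlinearity, and its energy is at most $2\sqrt6\,E$. By \eqref{eq:a1}, $\norm{u^n}_{L^\infty}\le e^{C(1+E)^2}$, where $C$ does not depend on $C_2$. Taking $C_2=C$, we get $|u^n|\le M$. The truncation is therefore never active, and $\Box u^n=g_n(u^n)(u^n)^5$.

On $[-M,M]$, the functions $g_n$ converge uniformly to $|v|^\delta$. Hence, at each time,
\[
\norm{f_n(u^n)-f_k(u^k)}_{L^2}\le C(M)\big(\norm{u^n}_{L^6}^2+\norm{u^k}_{L^6}^2\big)\norm{u^n-u^k}_{L^6}+o(1)\norm{u^k}_{L^6}^3
\]
as $n,k\to\infty$. By the energy estimate and Gronwall's inequality, $(u^n,u^n_t)$ converges in $\dot H^1\times L^2$, locally uniformly in time, to a solution of \eqref{eq:nlw}. The same difference estimate gives uniqueness in $C(\R,\cH)$.

The bounds \eqref{eq:a1}--\eqref{eq:a3} for $6^{1/4}u^n$ pass to the limit by lower semicontinuity. This gives \eqref{eq:m1} and \eqref{eq:m2}. It also gives $|u|^{p-1}u\in L^1(\R,H^1)$, and hence continuity and scattering in $\cH$. Finally,
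\[
\iint|u|^{2(p-1)}\,dx\,dt\le M^{2\delta}\iint u^8\,dx\,dt\le4\norm u_{L^8}^8 ,
\]
and \eqref{eq:m3} follows.

For the last assertion, consider the original data. Sobolev embedding gives $\norm{u_l}_{L^\infty}\lesssim M_0$ and $E\lesssim(1+M_0)^{6+\delta}$. Under either of the stated conditions, $(1+M_0)^\delta\lesssim1$. Thus $\cE\lesssim E\lesssim(1+M_0)^6$, and \eqref{eq:hyp} holds if $c'$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
When $\delta=0$, condition \eqref{eq:hyp} always holds. For data in $\cH$, the preceding proof gives $\norm{u^5}_{L^1L^2}\le C(1+E)^N$, and \eqref{eq:str} gives the corollary.

Approximate general data in $\dot H^1\times L^2$ by data in $\cH$. The corresponding solutions are uniformly bounded in $L^5L^{10}$. For any two of them, split $\R$ into a bounded number of intervals on which both have small $L^5L^{10}$ norm, and apply \eqref{eq:str} to their difference. This shows that the sequence is Cauchy in the norms of \eqref{eq:str}. The limit solves the equation, is unique in the stated class by the same argument, and inherits the bound.
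\end{proof}

\end{document}
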